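\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\kr}{\mathsf p}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]

\begin{document}

\title{Random Domino Tilings and the Width of the Arctic Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The arctic circle theorem says that the boundary of the temperate zone in a random domino tiling of the Aztec diamond of order $n$ lies within $o(n)$ of the inscribed circle. We find the thinnest concentric annulus containing this boundary. It extends about $2^{-13/6}n^{1/3}(\log n)^{2/3}$ outside the circle and about $2^{-1/6}n^{1/3}(\log n)^{1/3}$ inside it, and its two radii have independent Gumbel fluctuations. In particular we obtain the limit law, with explicit constants, of the Hausdorff distance between the boundary and the circle. The same holds for each of the four polar regions separately and for every bias between horizontal and vertical dominoes, and the extremes of the four regions are asymptotically independent.
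\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper gives a sharp form of the arctic circle theorem of Jockusch, Propp and Shor \cite{JPS}.

The {\bf Aztec diamond of order $n$} is the union of the unit lattice squares contained in $|x|+|y|\le n+1$. A checkerboard coloring divides the dominoes of a tiling into four classes, called north-, south-, east- and west-going. The {\bf north region} consists of the north-going dominoes that are linked to the boundary of the diamond by a chain of adjacent north-going dominoes. The other three {\bf polar regions} are defined in the same way, and what remains is the {\bf temperate zone}. It is proved in \cite{JPS} that for each $\epsilon>0$, with probability tending to 1, the boundary of the temperate zone of a uniformly random tiling stays within $\epsilon n$ of the circle of radius $n/\sqrt2$ about the origin.

Let $R_n^+$ be the radius of the smallest disk about the origin that contains the temperate zone, and $R_n^-$ the radius of the largest one contained in it. Throughout the paper
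\[
L=\log n,
\]
and a {\bf Gumbel variable} is one with distribution function $\exp(-e^{-y})$. Our main result is the following.

\begin{theorem}
\label{thm1}
There is a deterministic sequence $\beta_n=O(\log L)$ with the following property. For a uniformly random tiling of order $n$, define $\xi_n^+$ and $\xi_n^-$ by
\begin{align*}
R_n^+&=\frac n{\sqrt2}+2^{-13/6}\,n^{1/3}L^{-1/3}
\Bigl(L-\frac53\log L+\log\frac{3}{2^{1/3}\pi}+2\xi_n^+\Bigr),\\
R_n^-&=\frac n{\sqrt2}-2^{-1/6}\,n^{1/3}L^{-2/3}\bigl(L+\beta_n+\xi_n^-\bigr).
\end{align*}
Then $(\xi_n^+,\xi_n^-)$ converges in law to a pair of independent Gumbel variables. With probability tending to 1, the Hausdorff distance between the boundary of the temperate zone and the circle equals $R_n^+-n/\sqrt2$.
\end{theorem}

Thus the distance $\epsilon n$ in the arctic circle theorem can be replaced by $c\,n^{1/3}(\log n)^{2/3}$ for every $c>2^{-13/6}$, and for no $c<2^{-13/6}$. The centering of $R_n^+$ is fully explicit. We do not determine $\beta_n$ beyond the stated bound.

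We deduce Theorem~\ref{thm1} from a statement about the individual polar regions, which allows an arbitrary bias. Fix $0<p<1$, put $q=1-p$, and give a tiling with $2k$ horizontal dominoes probability $p^kq^{n(n+1)/2-k}$. The circle becomes the ellipse $\|(x,y)\|=n$, where
\[
\|(x,y)\|=\sqrt{x^2/p+y^2/q}
\]
(see \cite{CEP}). Let $\partial N$ be the closure of the part of the boundary of the north region that is interior to the diamond, and put
\[
M^+=\max_{z\in\partial N}\|z\|-n,\qquad M^-=n-\min_{z\in\partial N}\|z\|.
\]
Both are positive with probability tending to 1. Define
\begin{gather*}
\sigma=\Bigl(\frac{pn}{2q}\Bigr)^{1/3},\qquad
\Phi_+(h)=\frac43\Bigl(\frac h\sigma\Bigr)^{3/2},\qquad
\Phi_-(h)=\frac1{12}\Bigl(\frac h\sigma\Bigr)^{3},\\
\tau_n^+=\frac L3-\frac56\log L+\log\frac{\sqrt3\,(2p\sqrt q)^{1/3}}{4\sqrt\pi}.
\end{gather*}
The same definitions apply to the south region, and to the east and west regions after $p$ and $q$ are exchanged in $\sigma$ and $\tau_n^+$.

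\begin{theorem}
\label{thm2}
For each $p$ there is a deterministic sequence $\tau_n^-=L/3+O(\log L)$, used with $q$ in place of $p$ for the east and west regions, such that the eight variables
\[
\Phi_+(M^+)-\tau_n^+,\qquad \Phi_-(M^-)-\tau_n^-
\]
attached to the four polar regions converge jointly in law to independent Gumbel variables.
\end{theorem}

Here is the plan. Section~\ref{sec:shuffling} recalls two descriptions of a polar region, as a growth process and as the top member of a family of paths. Section~\ref{sec:tails} supplies tail bounds that remain valid near the points where the ellipse touches the diamond. Section~\ref{sec:reduction} cuts the boundary into nearly independent blocks and reduces Theorem~\ref{thm2} to counting the blocks that contain a large excursion. We count outward excursions in section~\ref{sec:outer} with a determinant. For inward excursions we have no usable formula, and section~\ref{sec:inner} relies on log-concavity instead. Section~\ref{sec:finish} assembles the proofs, and section~\ref{sec:conclusion} describes what is left open.

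Much has been learned about the arctic boundary since \cite{JPS}. Cohn, Elkies and Propp \cite{CEP} proved exponential bounds for macroscopic deviations. Johansson \cite{J00,J05} showed that the fluctuations at a given point have order $n^{1/3}$ and follow the Airy process on windows of length $n^{2/3}$; the points of tangency are treated in \cite{JN}. For lozenge tilings of polygons, Huang and Aggarwal \cite{H,AH} confined the boundary to within $n^{1/3+\delta}$ of its limit. Liao and Zhang \cite{LZ} recently proved Airy limits and one-point tail bounds for a family of six-vertex models that includes the Aztec diamond. Away from the tangency points, such tail bounds give a uniform error $O(n^{1/3}L^{2/3})$ by a union bound, but they give neither the constant nor a limit law.

The closest results concern the limiting processes. Basu and Bhattacharjee \cite{BB} found the leading order of the maximum and minimum of the Airy$_1$ and Airy$_2$ processes on long intervals. Chen and Pu \cite{CP} proved a Gumbel law for the maximum of the Airy$_1$ process, and observed that it also follows from estimates of Ferrari and Liu. These results do not transfer to the whole arctic boundary, which consists of about $n^{1/3}$ Airy windows with varying scales, and we know of no earlier limit law on the side of the minimum.

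Several of our tools are borrowed. The blocking scheme goes back to Pickands \cite{P}. Decoupling by confining optimal paths to corridors is standard, and is used for extrema in \cite{BB}. Determinants with hitting kernels appear in \cite{CQR,CP}, and the resampling of the top path is the method of Corwin and Hammond \cite{CH}. Log-concavity of passage times and related ensembles was established by Baslingker, Krishnapur and Madiman \cite{BKM}.

\section{Shuffling and Paths}
\label{sec:shuffling}

\subsection{Growth}

Domino shuffling \cite{EKLP} builds the random tiling in rounds. We use the following facts from \cite[sections 2, 3 and 7]{JPS}. Round $t$ produces a tiling of order $t$. It ends by filling disjoint 2-by-2 holes independently, horizontally with probability $p$ and vertically with probability $q$. After round $t$ the north region is a Young diagram, whose {\bf cell} $(i,j)$, $i,j\ge1$, is the domino centered at $(i-j,\,t+\frac32-i-j)$. A {\bf growth corner} is a cell that can be added to the diagram. In round $t$ each growth corner $(i,j)$ is the upper half of a hole centered at $(i-j,\,t+1-i-j)$, and it is added exactly when that hole is filled horizontally. The other regions obey the rotated rules.

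Let $w(v)$ be the number of rounds in which $v$ is a growth corner. These {\bf weights} are independent, with $\Prob(w=k)=pq^{k-1}$ for $k\ge1$. Let $T(u,v)$ be the largest total weight of an up-right path from $u$ to $v$, both ends included. Then $v$ is added in round $T(v):=T((1,1),v)$. We write $|(i,j)|=|i|+|j|$.

From now on the diamond has order $n-1$. This simplifies the formulas and does not affect the theorems. The north region is then $\cY=\{v:T(v)<n\}$, and we let $\Lambda_j$ be the length of its $j$th row. The cell $(i,j)$ lies within $O(1)$ of the point $(i-j,n-i-j)$, whose norm we call $\rho(i,j)$. With
\[
\mu(i,j)=\frac{i+j+2\sqrt{qij}}p
\]
we have
\begin{equation}
\label{eq:rho}
pq(\rho^2-n^2)=(pn-i-j)^2-4qij=p(n-\mu)\bigl(p(n-\mu)+4\sqrt{qij}\bigr).
\end{equation}
The north arc of the ellipse is the curve $\mu=n$. It is parametrized by $(i,j)=n(\sin^2\alpha,\sin^2\beta)$ with $\alpha+\beta=\arcsin\sqrt p$. For $0<j<pn$ put
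\begin{equation}
\label{eq:scales}
\begin{gathered}
\lambda_j=n\sin^2\alpha=\bigl(\sqrt{p(n-j)}-\sqrt{qj}\bigr)^2,\qquad
\theta_j=\alpha-\beta,\qquad s_j=\frac{\sin2\beta}{\sqrt{pq}},\\
\sigma_j^3=\frac{n(\sin2\alpha\sin2\beta)^2}{2pq}=\sigma^3\Bigl(1-\frac{\sin^2\theta_j}p\Bigr)^2 .
\end{gathered}
\end{equation}
Here $s_j=-\partial_i\rho$ at $(\lambda_j,j)$, so that
\[
X_j=s_j(\lambda_j-\Lambda_j)
\]
measures how far the end of row $j$ lies outside the ellipse. Its natural scale will be $\sigma_j$, which is largest at the middle of the arc.

We work mostly with the rows in $J=[\epsilon n,(p-\epsilon)n]\cap\mathbb Z$, where $\epsilon$ is a small constant chosen in section~\ref{sec:reduction}. Positive constants $c,C$ may depend on $p$ and $\epsilon$. All estimates are uniform in $j\in J$, and they persist when $\epsilon$ is halved.

\subsection{Paths}

The following description is from Johansson \cite[section 2]{J05}. Tilings correspond to integer arrays $x_k^t$ ($k\ge1$, $0\le t\le2n-2$) such that $x_k^t=1-k$ whenever $k\ge n$ or $t\in\{0,2n-2\}$, and
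\begin{equation}
\label{eq:array}
0\le x_k^{2r+1}-x_k^{2r}\le1,\qquad x_{k+1}^{2r-1}<x_k^{2r}\le x_k^{2r-1}.
\end{equation}
The probability of an array is proportional to $(q/p)^{\frac12\sum|x_k^{t+1}-x_k^t|}$. Since the signs of the increments are known, this is the exponential of a linear function. Put a {\bf particle} at $(j,i)$ if $i=n-j-x_k^{2(n-j)-1}$ for some $k$. The first particle in row $j$ comes from the top path $x_1$ and is at $i=\Lambda_j$.

The particles form a determinantal process. Let
\[
\kappa(z)=\frac{q+pz}{1-z},\qquad F_{j,i}(z)=z^{-i}(1-z)^j(q+pz)^{n-j},
\]
\[
g(j,i)=\frac1{2\pi\mathrm i}\oint F_{j,i}(z)\frac{dz}z,\qquad
f(j,i)=\frac1{2\pi\mathrm i}\oint\frac{dz}{zF_{j,i}(z)},
\]
where the first contour goes counterclockwise around 0 and the second clockwise around 1. Note that $g(j,i)=0$ for $i<0$. For $v=(j,i)$ and $v'=(j',i')$ with $0\le i,i'<n$, the correlation kernel is
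\begin{equation}
\label{eq:kernel}
K(v,v')=\sum_{k\ge0}f(j,i-k)\,g(j',i'-k)-\phi(v,v'),
\end{equation}
where $\phi(v,v')$ is the coefficient of $z^{i'-i}$ in $\kappa^{j-j'}$ if $j'<j$, and is 0 otherwise. This is \cite[(2.16)--(2.20)]{J05} at odd times, after rescaling the variables by $\sqrt{q/p}$, expanding $1/(z-w)$, and removing a conjugation. It is derived there for $p>\frac12$ and extends to all $p$ because correlations are rational in $p$.

The kernel $\phi$ counts weighted {\bf free paths}. These move from row $j$ to row $j-1$ by a step $k\ge0$ in $i$, whose weight $\kappa_k$ is the coefficient of $z^k$ in $\kappa$. The {\bf walk with tilt $z$}, for $0<z<1$, has step law $\kappa_kz^k/\kappa(z)$ and mean step $\chi(z)=z\kappa'(z)/\kappa(z)$.

We also need a second form of the kernel \cite[(2.23)--(2.25)]{J05}. Let $\kr_0,\dots,\kr_{n-1}$ be the Krawtchouk functions, an orthonormal basis of $\ell^2\{0,\dots,n-1\}$. For $j'<j$ put $\omega_k^2=\binom{n-1}{j+k}/\binom{n-1}{j'+k}$. Up to conjugation,
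\begin{equation}
\label{eq:kraw}
\begin{gathered}
K(v,v)=\sum_{k<j}\kr_k(i)^2,\qquad
K(v,v')=-\sum_{k\ge0}\omega_k\,\kr_{j+k}(i)\,\kr_{j'+k}(i'),\\
K(v',v)=\sum_{k<0}\omega_k^{-1}\,\kr_{j+k}(i)\,\kr_{j'+k}(i'),
\end{gathered}
\end{equation}
where terms with an index outside $[0,n-1]$ are omitted.

\section{Tail Estimates}
\label{sec:tails}

For $q<\gamma<1$ let $\mu_\gamma$ be the linear function
\[
\mu_\gamma(i,j)=\frac i{1-\gamma}+\frac{j\gamma}{\gamma-q},
\qquad\text{so that}\qquad \mu=\min_\gamma\mu_\gamma .
\]

\begin{proposition}
\label{prop:tails}
{\rm(a)} For all $i,j\ge1$ and $0<\Delta\le1$, with $m=\min(i,j)$ and constants depending only on $p$,
\[
\Prob\bigl(T(i,j)\ge\mu+\Delta\sqrt{ij}\bigr)\le e^{-cm\Delta^{3/2}},\qquad
\Prob\bigl(T(i,j)\le\mu-\Delta\sqrt{ij}\bigr)\le Ce^{-cm^2\Delta^3}.
\]
{\rm(b)} If $\gamma$ lies in a fixed compact subset of $(q,1)$, $|v|\le R$ and $0<s\le R$, then
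\[
\Prob\bigl(T(v)\ge\mu_\gamma(v)+s\bigr)\le\exp(-cs^{3/2}R^{-1/2}).
\]
\end{proposition}

\begin{proof}
For the upper tails we use an identity of Rains, in the form given for exponential weights in \cite{EJS}. Subtract 1 from each weight, so that the weights are geometric on $\{0,1,\dots\}$ with ratio $q$. For $q<\gamma_1\le\gamma_2<1$, add independent geometric weights of ratio $\gamma_1$ on the horizontal axis and $q/\gamma_2$ on the vertical axis. Let $G$ be the passage time from $(0,0)$; then $T(i,j)\le G(i,j)+i+j$.

When $\gamma_1=\gamma_2$, the increments of $G$ up a column are independent geometric variables of ratio $q/\gamma_2$. This is the Burke property. It follows by induction from the fact that if $U,V,w$ are independent with ratios $\gamma,q/\gamma,q$, then $(w+(U-V)^+,w+(V-U)^+)$ has the law of $(U,V)$. In general, the factor $(\gamma_2/\gamma_1)^{G(i,0)}$ changes the horizontal ratio from $\gamma_1$ to $\gamma_2$, and so
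\[
\E(\gamma_2/\gamma_1)^{G(i,j)}=\Bigl(\frac{1-\gamma_1}{1-\gamma_2}\Bigr)^i\Bigl(\frac{1-q/\gamma_2}{1-q/\gamma_1}\Bigr)^j .
\]
Markov's inequality gives
\[
\Prob(T(v)\ge y)\le\exp\Bigl(-\int_{\gamma_1}^{\gamma_2}\bigl(y-\mu_\gamma(v)\bigr)\frac{d\gamma}\gamma\Bigr).
\]
For (b), integrate over an interval of length $c\sqrt{s/R}$ adjacent to $\gamma$, on the side where the first-order change of $\mu_\gamma(v)$ is nonpositive. For (a), assume $i\ge j$. The minimizing $\gamma$ has $\gamma-q\asymp\sqrt{j/i}$ and $1-\gamma\asymp1$, and near it $\partial_\gamma^2\mu_\gamma=O(i^{3/2}j^{-1/2})$. Integrate over an adjacent interval of length $c\sqrt{\Delta j/i}$.

For the lower tail write the cell as $(M,N)$ with $M\ge N$, and put $R=\sqrt{MN}$. We may assume that $N\Delta^{3/2}$ is large. By \cite[Proposition 1.3]{J00}, $T(M,N)-M$ is distributed as the largest point of the $N$-point orthogonal polynomial ensemble with Meixner weight $\binom{x+M-N}xq^x$. Let $\cal P$ be the space of polynomials of degree less than $N$, with the $L^2$ norm of this weight. Then $\Prob(T-M\le s)$ is the product of the eigenvalues of the form $\|1_{x\le s}\,u\|^2$ on $\cal P$, all of which lie in $[0,1]$. It suffices to find a subspace of dimension $cN\Delta^{3/2}$ on which this form is at most $e^{-cN\Delta^{3/2}}\|u\|^2$.

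In the basis of orthonormal polynomials, multiplication by $x$ is tridiagonal, with diagonal and off-diagonal entries
\[
b_k=\frac{k+(k+M-N+1)q}p,\qquad a_k=\frac{\sqrt{qk(k+M-N)}}p .
\]
Put $E=b_N+2a_N=\mu-M+q/p$; it is enough to treat $s=E-\Delta R$. For $k\le2N$ we have $|b_k-b_N|+a_k+a_{k+1}\le C_1R$, with $C_1\ge1$. Hence $\|(x-b_N)^Nu\|\le(C_1R)^N\|u\|$ on $\cal P$, and with $s_0=b_N-eC_1R$,
\[
\|1_{x<s_0}\,u\|\le e^{-N}\|u\|\qquad(u\in{\cal P}).
\]

Let $\ell=\lfloor c_1\Delta N\rfloor$ with $c_1$ small. Among the indices in $[N-2\ell,N-\ell)$ choose $cN\Delta^{3/2}$ non-adjacent intervals of length $\lceil C_2\Delta^{-1/2}\rceil$, with $C_2$ large. On each interval take the coefficient vector given by one arch of a sine. On these indices $b_k$ and $a_k$ are within $Cc_1\Delta R$ of $b_N$ and $a_N$. Therefore every unit vector $u$ in the span satisfies
\[
\langle u,xu\rangle\ge E-Cc_1\Delta R-C\Delta R/C_2^2\ge s+\Delta R/2 .
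\]
Let $U$ be the Chebyshev polynomial of degree $\ell$, rescaled to $[s_0,s]$. The function $(U^2-1)1_{x\ge s}$ is convex, nondecreasing and at most $U^2$. Jensen's inequality gives
\[
\|Uu\|^2\ge U(s+\Delta R/2)^2-1\ge e^{c\ell\sqrt\Delta}.
\]
On the other hand $Uu\in\cal P$ and $\|1_{[s_0,s]}Uu\|\le1$. So the products $Uu$ form the required subspace.
\end{proof}

Away from the axes the sharp constant in the lower tail is known. Put
\[
\varsigma(i,j)=p^{-1}q^{1/6}(ij)^{-1/6}\bigl(\sqrt i+\sqrt{qj}\bigr)^{2/3}\bigl(\sqrt j+\sqrt{qi}\bigr)^{2/3}.
\]
Baik, Deift, McLaughlin, Miller and Zhou \cite[Theorem 1.1]{BDMMZ} proved that, uniformly for large $v=(i,j)$ with $i/j$ bounded above and below and for $C\le x\le c|v|^{2/3}$,
\begin{equation}
\label{eq:bdmmz}
\log\Prob\bigl(T(v)\le\mu(v)-x\varsigma(v)\bigr)=-x^3/12+O\bigl(\log x+x^4|v|^{-2/3}\bigr).
\end{equation}
On the arc we have $\partial_i\mu=\cos\beta/(\sqrt p\sin\alpha)$, and substitution gives $\sigma_j=s_j\varsigma/\partial_i\mu$. Since $\Lambda_j\ge i$ means $T(i,j)<n$, it follows that
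\begin{equation}
\label{eq:onein}
\log\Prob(X_j\le-h)=-\tfrac1{12}(h/\sigma_j)^3+O(\log L)\qquad(j\in J,\ h\asymp n^{1/3}L^{1/3}).
\end{equation}

\section{Reduction}
\label{sec:reduction}

\subsection{The ends of the arc}

We first show that only the rows in $J$ matter.

\begin{proposition}
\label{prop:ends}
There is $C_0$, independent of $\epsilon$, such that with probability tending to 1 the following holds. Each $X_j$ with $j\in J$ equals $\|z\|-n+O(1)$ for a point $z\in\partial N$ at the end of row $j$. For each $z\in\partial N$, either $\|z\|-n$ is within $O(1)$ of the interval between $X_j$ and $X_{j+1}$ for some $j,j+1\in J$, or
\[
-C_0(\epsilon nL)^{1/3}\le\|z\|-n\le C_0(\epsilon nL^2)^{1/3}.
\]
\end{proposition}

\begin{proof}
Write $m=\min(i,j)$. By Proposition~\ref{prop:tails}(a) we may assume that all cells of $[1,n]^2$ with $m\ge n^{1/4}$ satisfy
\begin{equation}
\label{eq:crude}
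-CL^{1/3}m^{-2/3}\sqrt{ij}\le T-\mu\le CL^{2/3}m^{-2/3}\sqrt{ij}.
\end{equation}
By summing weights along a single path, we may also assume that $i+j\le pn+\sqrt n\,L$ on $\cY$. Each point of $\partial N$ is within $O(1)$ of a cell $(i,j)\in\cY$ for which $(i+1,j)$ or $(i,j+1)$ is not in $\cY$.

If $m>2\epsilon n$, then $j,j+1\in J$ and $\Lambda_{j+1}\le i\le\Lambda_j$. On $J$, \eqref{eq:crude} gives $\Lambda_j-\lambda_j=O(n^{1/3}L)$. Linearizing $\rho$ then yields the first alternative, as well as the first assertion.

Suppose that $m\le2\epsilon n$. For a cell in $\cY$, \eqref{eq:rho} and \eqref{eq:crude} give $\rho^2-n^2\ge-Cn(mL)^{1/3}$ if $m\ge n^{1/4}$. If $m<n^{1/4}$, then $\rho^2-n^2\ge-4ij/p\ge-Cn^{5/4}$. Now consider the adjacent cell outside $\cY$, and call it $(i,j)$. If $i+j\ge pn$, then $\rho^2-n^2\le CnL^2$ by \eqref{eq:rho}. If $i+j<pn$ and $m\ge n^{1/4}$, then $n-\mu\le T-\mu$ gives $\rho^2-n^2\le Cn(mL^2)^{1/3}$. In the remaining case, raise the coordinates to at least $n^{1/4}$. The new cell is still outside $\cY$, so \eqref{eq:crude} gives $pn-i-j\le Cn^{5/8}$, whence $\rho^2-n^2\le Cn^{5/4}$.
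\end{proof}

We fix $\epsilon$ so that $C_0(\epsilon n)^{1/3}<\sigma/10$. The second alternative is then irrelevant at the levels occurring in Theorem~\ref{thm2}.

\subsection{Independence}

Put
\[
\eta=n^{1/3}/L,\qquad r=\lfloor nL^{-6}\rfloor,\qquad m_0=\lfloor n^{2/3}L^{-8}\rfloor,\qquad v_j=(\lfloor\lambda_j\rfloor,j),
\]
and $Y(v)=T(v)-\mu(v)$. The multiples of $m_0$ in $J$ are the {\bf mesh points}. Let $\cC$ be a closed cone, avoiding the axes, that contains a neighborhood of the directions of the $v_j$, $j\in J$. Let $\Gamma\subset(q,1)$ be a compact interval whose interior contains the minimizing $\gamma$ for every direction in $\cC$.

The {\bf good event} is that all weights in $[1,n]^2$ are at most $L^2$ and that, for $R\in\{r,n\}$ and all $u\le v$ in $[1,n]^2$ with $|v-u|\le3R$,
\begin{align*}
T(u,v)&\le\mu_\gamma(v-u)+R^{1/3}L&&\text{for all }\gamma\in\Gamma,\\
T(u,v)&\ge\mu(v-u)-R^{1/3}L&&\text{if }v-u\in\cC\text{ and }|v-u|\ge\sqrt n .
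\end{align*}
By Proposition~\ref{prop:tails} its probability is $1-O(e^{-cL^{3/2}})$. We call such a probability {\bf overwhelming}.

\begin{proposition}
\label{prop:indep}
{\rm(a)} On the good event, for $j,j'\in J$ with $|j-j'|\le m_0$,
\[
|X_j|\le Cn^{1/3}L,\qquad X_j=\frac{\sigma_j}{\varsigma(v_j)}\,Y(v_j)+O(\eta),\qquad |X_j-X_{j'}|\le C\eta .
\]
{\rm(b)} There are variables $\tilde X_j$ such that $\max_J|X_j-\tilde X_j|\le C\eta$ with overwhelming probability. They are increasing functions of a family of independent variables, and $\tilde X_j,\tilde X_{j'}$ depend on disjoint subfamilies if $|j-j'|\ge n^{2/3}L^8$. The families for the four polar regions are independent.
\end{proposition}

\begin{proof}
Work on the good event. Let $v$ be within $n^{2/3}$ of some $v_j$, and let $\gamma$ minimize $\mu_\gamma(v)$. The linear function $\mu'_\gamma=\partial_\gamma\mu_\gamma$ vanishes on the line through $0$ and $v$, and $|\mu_\gamma'(z)|$ is comparable to the distance from $z$ to that line. If $z$ lies on an optimal path to $v$, then for small $\zeta$,
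\begin{align*}
\mu(v)-Cn^{1/3}L\le T(v)&\le\mu_{\gamma+\zeta}(z)+\mu_{\gamma-\zeta}(v-z)+Cn^{1/3}L\\
&\le\mu(v)+2\zeta\mu'_\gamma(z)+Cn\zeta^2+Cn^{1/3}L .
\end{align*}
Taking $\zeta=\pm n^{-1/3}L^{1/2}$ shows that the path stays within $n^{2/3}L$ of the line.

Let $v'$ be another such point with $|v'-v|\le Cm_0$, and take $z$ on the optimal path to $v$ with $|v-z|=r$. Then
\[
T(v')-T(v)\ge T(z,v')-T(z,v)\ge\mu(v'-z)-\mu(v-z)-2\eta .
\]
The directions of $v-z$ and $v$ differ by $O(n^{2/3}L/r)$, and $\nabla\mu$ depends only on the direction. So the right side is $\mu(v')-\mu(v)+O(\eta)$. Exchanging $v$ and $v'$ gives $|Y(v)-Y(v')|\le C\eta$.

The good event forces $\Lambda_j-\lambda_j=O(n^{1/3}L)$. We have $T(\Lambda_j,j)<n\le T(\Lambda_j+1,j)$, and $Y$ is within $C\eta$ of $Y(v_j)$ at both of these cells. Hence $Y(v_j)=(\lambda_j-\Lambda_j)\,\partial_i\mu(v_j)+O(\eta)$, and (a) follows.

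For (b), the {\bf corridor} of $j$ consists of the cells $z\le v_j$ with $|z|\ge r$ that lie within $n^{2/3}L$ of the line through $0$ and $v_j$. Corridors are disjoint when $|j-j'|\ge n^{2/3}L^8$. Consider paths inside the corridor from a cell $z$ with $|z|=r$ to $v_j$, and let $\tilde T_j$ be the maximum of $\mu(z)$ plus the weight of the path. We have $T(z)=\mu(z)+O(\eta)$ for all such $z$, and the optimal path to $v_j$ runs through the corridor. So $\tilde T_j=T(v_j)+O(\eta)$, and we set
\[
\tilde X_j=\sigma_j\bigl(\tilde T_j-\mu(v_j)\bigr)/\varsigma(v_j).
\]

The weights of different regions are dependent, because one hole can serve growth corners of two regions. To separate them, give each cell of each region its own infinite stack of independent coins. If a hole serves exactly one growth corner, fill it using the next coin in that cell's stack. Fill all other holes using fresh coins. This is still the shuffling algorithm. Let $\tilde w(v)$ be the position of the first success in the stack of $v$. These variables are independent over all cells and regions, and $\tilde w(v)=w(v)$ unless $v$ shares a hole at some time.

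Fix a small $a>0$. Summing weights along single paths shows that, with overwhelming probability, in every round $t\ge r-1$,
\begin{equation}
\label{eq:apart}
|u|\le(p+a)t\ \text{ (north, south)},\qquad |u|\le(q+a)t\ \text{ (east, west)}
\end{equation}
for all growth corners $u$. The east and west holes then have $|x|\ge(p-a)t$, while the north holes have $y>0$ and the south holes have $y<0$. A north cell $u\in\cC$ with $|u|\ge r$ can be a growth corner only in rounds $t\ge r-1$, and its hole has $|x|\le(1-c)|u|<(p-a)t$. So no corridor cell ever shares a hole, and the same holds for the other regions. We may therefore compute $\tilde T_j$ from $\tilde w$ instead of $w$.
\end{proof}

\subsection{Blocks}

Let $Q=\exp(L^{1/10})$. Cut $J$ alternately into {\bf blocks} of length $\lfloor n^{2/3}Q\rfloor$ and {\bf gaps} of length $\lceil n^{2/3}L^8\rceil$, counting any remainder as a gap. Summing over blocks $\cB$, define
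\[
\nu_+(h)=\sum_\cB\Prob\Bigl(\max_{j\in\cB}X_j\ge h\Bigr),\qquad
\nu_-(h)=\sum_\cB\Prob\Bigl(\min_{j\in\cB}X_j\le-h\Bigr).
\]
A level $h=h_n$ is {\bf admissible} for $\nu_\pm$ if $\Phi_\pm(h)=L/3+O(\log L)$. Changing an admissible level by $O(\eta)$ changes $\Phi_\pm(h)$ by $o(1)$. The next two sections prove the following.

\begin{proposition}
\label{prop:count}
For either sign, and for a suitable $\tau_n^-=L/3+O(\log L)$: if $\Phi_\pm(h)-\tau_n^\pm\to y$, then $\nu_\pm(h)\to e^{-y}$.
\end{proposition}

\section{The Outer Radius}
\label{sec:outer}

The idea is that a particle far outside the ellipse moves like a free path, so the number of excursions is the flux of a random walk through a barrier.

\subsection{Saddle points}

We have $z\,\partial_z\log F_{j,i}=\psi_j(z)-i$, where
\[
\psi_j=p(n-j)+qj-j\kappa-pq(n-j)/\kappa,\qquad \partial_j\psi_j=-\chi .
\]
On $(0,1)$ the function $\psi_j$ increases to its maximum $\lambda_j$, attained at the point $z_c$ with $\kappa(z_c)^2=pq(n-j)/j$, and then decreases. In particular $\lambda_j$ is convex in $j$, with derivative $-\chi(z_c)$. Put $t=\log z$, so that $d\kappa/dt=(\kappa-q)(\kappa+p)$. Then
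\[
\psi_j=\lambda_j-A(t-t_c)^2+O(n|t-t_c|^3),\qquad
A=\frac{n\sqrt{pq}\,\sin^22\alpha}{2\sin2\beta}=\frac{\sigma_j^3}{s_j^3}.
\]
Let $V=d\chi/dt$ at $z_c$. At the middle of the arc, $A=np\sqrt q/2$ and $V=2\sqrt q$.

Take an integer $b$ with $d:=\lambda_j-b\asymp n^{1/3}L^{2/3}$, and let $z_-<z_+$ be the roots of $\psi_j=b$. Put
\[
\delta=\sqrt{d/A}\asymp n^{-1/3}L^{1/3},\qquad B=2A\delta\asymp n^{2/3}L^{1/3},\qquad \ell=\lfloor n^{2/3}L^{-1/3}\rfloor .
\]
Then $t_\pm-t_c=\pm\delta+O(\delta^2)$, the derivative $d\psi_j/dt$ at $z_\pm$ is $\mp(1+o(1))B$, and
\[
I:=\log\frac{F_{j,b}(z_+)}{F_{j,b}(z_-)}=\frac43d^{3/2}A^{-1/2}+o(1).
\]

\begin{proposition}
\label{prop:saddle}
We have $|g(j,i)|\le CB^{-1/2}F_{j,i}(z_-)$ for all $i$, and
\[
|f(j-m,i)|\le CB^{-1/2}/F_{j-m,i}(z_+)\qquad\text{for }0\le m\le\ell,\ i\le b+C\ell .
\]
If $i-b=O(n^{1/3})$ in the first case, or $i-b-m\chi(z_c)=O(n^{1/3})$ in the second, then $g$ or $f$ is asymptotic to the right side with $C$ replaced by $(2\pi)^{-1/2}$.
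\end{proposition}

\begin{proof}
For $g$, integrate over $z=z_-e^{\mathrm i\vartheta}$. On this circle $\log|F_{j,i}|$ is a concave function of $\cos\vartheta$, with derivative $(1+o(1))B$ at $\cos\vartheta=1$. Hence $|F_{j,i}|\le F_{j,i}(z_-)e^{-cB\vartheta^2}$ for $|\vartheta|\le\pi$.

For $f$, integrate over $\kappa=\kappa(z_+)e^{\mathrm i\vartheta}$. Since $z=(\kappa-q)/(\kappa+p)$,
\[
f(j-m,i)=\frac1{2\pi}\int_{-\pi}^{\pi}(\kappa-q)^{i-1}(\kappa+p)^{n-i-1}\kappa^{j-m-n+1}\,d\vartheta .
\]
For $b\le i\le b+C\ell$ the first two exponents are positive, so the logarithm of the modulus is again concave in $\cos\vartheta$. Its derivative at $\cos\vartheta=1$ is at least $cB-O(\ell)$, and $\ell=o(B)$. This gives the bound for such $i$. The bound for $i<b$ follows because $|z|\ge z_+$ on the contour.

In the stated ranges, the first $t$-derivative of the phase at $z_\pm$ is $O(n^{1/3})=o(B^{1/2})$. The second has size $(1+o(1))B$, and the third is $O(n)=o(B^{3/2})$. Laplace's method gives the asymptotics.
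\end{proof}

Since $F_{j,i-k}=z^kF_{j,i}$, summing geometric series in \eqref{eq:kernel} gives
\begin{equation}
\label{eq:oneout}
\E\,\#\{\text{particles }(j,i):i\le b\}\le\frac{Ce^{-I}}{B\delta^2}\le e^{-I}.
\end{equation}
For the rest of this section $h$ is admissible and $b_j=\lfloor\lambda_j-h/s_j\rfloor$. Thus $X_j\ge h$ exactly when row $j$ has a particle with $i\le b_j$. We attach a subscript $j$ to the quantities above, taken at $b=b_j$. By \eqref{eq:scales},
\begin{equation}
\label{eq:I}
I_j=\Phi_+(h)\,\frac p{p-\sin^2\theta_j}+o(1).
\end{equation}
In particular $\Prob(X_j\ge h)\le n^{-1/3}L^C$.

\subsection{Short intervals}

\begin{proposition}
\label{prop:short}
$\displaystyle\Prob\Bigl(\max_{0\le m<\ell}X_{j-m}\ge h\Bigr)=(1+o(1))\,\frac{\ell\,V_je^{-I_j}}{4\pi B_j}$.
\end{proposition}

\begin{proof}
We drop the subscript $j$. Let $\cR=\{(j-m,i):0\le m<\ell,\ 0\le i\le b_{j-m}\}$. The complementary probability is $\det(1-K)$ on this finite set. For $v=(j',i')$ write $f_k(v)=f(j',i'-k)$ and $g_k(v)=g(j',i'-k)$.

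For $i\ge0$ and $v\in\cR$, let $H(i,v)$ be the total weight of the free paths from $(j,i)$ that first enter $\cR$ at $v$. Put $\tilde g_k(v)=\sum_ig_k(j,i)H(i,v)$. Because $F_{j-1,i}=\kappa F_{j,i}$, the function $g_k$ is carried from row to row by $\phi$. Splitting paths at their first entrance therefore gives $g_k=\tilde g_k(1+\phi)$ on $\cR$. As $\det(1+\phi)=1$, we obtain
\[
\det(1-K)=\det(1-{\cal M}),\qquad
{\cal M}_{kl}=\sum_{i,v}g_k(j,i)\,H(i,v)\,f_l(v)\quad(k,l\ge0).
\]
By Proposition~\ref{prop:saddle}, $|{\cal M}_{kl}|\le CB^{-1}Sz_-^kz_+^{-l}$, where
\[
S=\sum_{i,v}\frac{F_{j,i}(z_-)H(i,v)}{F_v(z_-)}\cdot\frac{F_v(z_-)}{F_v(z_+)} .
\]
The first fraction is the probability that the walk with tilt $z_-$, started at $(j,i)$, first enters $\cR$ at $v$.

The terms with $i\le b$ have $v=(j,i)$ and contribute $O(e^{-I}/\delta)$. Suppose $i>b$. The steps are nonnegative, and
\begin{equation}
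\label{eq:barrier}
b_{j-m}-b=m\chi(z_c)+O(\ell^2/n).
\end{equation}
So the entrance point $v=(j-m,i')$ has $i'=b_{j-m}+O(1)$. At such a point
\[
\log\frac{F_v(z_+)}{F_v(z_-)}=I+\int_{t_-}^{t_+}\bigl(m\chi-(i'-b)\bigr)dt
=I+O(\ell\delta^3+\delta\ell^2/n)=I+o(1).
\]
Let $S_m$ be the displacement of the walk after $m$ steps, and put $W=\max_{0\le m<\ell}(b_{j-m}-b-S_m)$. The walk from $i$ enters $\cR$ exactly when $i-b\le W$. Its mean step is $\chi(z_c)-V\delta+O(\delta^2)$. By \eqref{eq:barrier} and Doob's inequality,
\[
\E|W-V\delta\ell|=O(\ell^{1/2}+\ell^2/n)=o(\delta\ell).
\]
Since $\delta\ell\asymp n^{1/3}$ and $1/\delta=o(n^{1/3})$, we conclude that $S=(1+o(1))e^{-I}V\delta\ell$. Moreover, all but a fraction $o(1)$ of $S$ comes from $b<i\le b+2V\delta\ell$.

For those $i$, and for $k\le n^{1/3}$, the asymptotic form of Proposition~\ref{prop:saddle} applies to both $g_k(j,i)$ and $f_k(v)$. Larger $k$ are negligible because $\delta n^{1/3}\to\infty$. Therefore
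\[
\operatorname{tr}{\cal M}\sim\frac S{2\pi B}\cdot\frac1{1-z_-/z_+}\sim\frac{\ell Ve^{-I}}{4\pi B}.
\]
After a diagonal conjugation, $|{\cal M}_{kl}|\le CB^{-1}S(z_-/z_+)^{(k+l)/2}$. Hadamard's inequality now gives $\det(1-{\cal M})=1-\operatorname{tr}{\cal M}+O((S/B\delta)^2)$, and $S/B\delta\asymp\operatorname{tr}{\cal M}\to0$.
\end{proof}

\subsection{Counting the excursions}

\begin{proposition}
\label{prop:pairout}
If $j,j'\in J$ and $j-j'\ge n^{2/3}L^{-1/2}$, then
\[
\Prob(X_j\ge h,\ X_{j'}\ge h)\le n^{-1/3}L^Ce^{-cL^{1/6}}.
\]
\end{proposition}

\begin{proof}
Let $e_j$ be the expectation in \eqref{eq:oneout}. The probability is at most $e_je_{j'}-\sum K(v,v')K(v',v)$, summed over $i\le b_j$ and $i'\le b_{j'}$. Use the form \eqref{eq:kraw}, in which
\[
\omega_{k+1}^2/\omega_k^2\le1-(j-j')/n .
\]
Let $\cal K$ be the matrix $K(v,v')/\omega_0$, restricted to these $i$ and $i'$. Since $\omega_k\ge\omega_0$ for $k<0$, the Cauchy--Schwarz inequality bounds the sum in absolute value by $\|{\cal K}\|\sqrt{e_je_{j'}}$.

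Split the series for $\cal K$ at $k_0=\lfloor c_1n^{1/3}L^{2/3}\rfloor$, with $c_1$ so small that $\lambda_{j+k_0}-b_j\ge d_j/2$. By orthonormality, the terms with $k\ge k_0$ have operator norm at most $\omega_{k_0}/\omega_0\le e^{-cL^{1/6}}$. The terms with $k<k_0$ have squared Hilbert--Schmidt norm at most $\sum_{k<j+k_0}\sum_{i\le b_j}\kr_k(i)^2$. This is the expected number of particles of row $j+k_0$ with $i\le b_j$, and it is at most $n^{-c}$ by \eqref{eq:oneout}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count} for $\nu_+$]
For an upper bound, cover each block by intervals of length $\ell$. For a lower bound, use intervals of length $\ell$ separated by $\lceil n^{2/3}L^{-1/2}\rceil=o(\ell)$, and apply the Bonferroni inequality. On the good event, if two of these intervals reach level $h$, then a mesh point in each reaches $h-C\eta$. At most $n^{1/3}QL^C$ pairs of mesh points share a block, so by Proposition~\ref{prop:pairout} the pair terms total $o(1)$.

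The quantity $V_je^{-I_j}/B_j$ is constant on each block up to a factor $1+o(1)$, and the gaps are a fraction $o(1)$ of the rows. Proposition~\ref{prop:short} thus gives
\[
\nu_+(h)=(1+o(1))\sum_{j\in J}\frac{V_je^{-I_j}}{4\pi B_j}+o(1).
\]
By \eqref{eq:I} the sum concentrates near $\theta=0$. There
\[
|dj/d\theta|=n\sqrt p/2,\qquad V=2\sqrt q,\qquad
B=2A^{2/3}(3I/4)^{1/3}(1+o(1))\sim2^{-1/3}(np\sqrt q)^{2/3}L^{1/3}.
\]
Also $I_j-\Phi_+(h)$ is approximately $L\theta_j^2/3p$. Laplace's method shows that the sum is asymptotic to
\[
\frac{n\sqrt p}2\sqrt{\frac{3\pi p}L}\cdot\frac{2\sqrt q\;e^{-\Phi_+(h)}}{4\pi\,2^{-1/3}(np\sqrt q)^{2/3}L^{1/3}}
=e^{\tau_n^+-\Phi_+(h)}.\qedhere
\]
\end{proof}

\section{The Inner Radius}
\label{sec:inner}

An inward excursion displaces many paths, and we cannot compute its probability exactly. What the Gumbel law requires, however, is only the ratio of this probability at two nearby levels. We will represent each excursion by its deepest mesh point. The probability that a given mesh point plays this role is log-concave in the depth, so rough asymptotics for it can be differentiated.

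In this section $h$ is admissible for $\nu_-$, so that $\Prob(X_j\le-h)\le n^{-1/3}L^C$ by \eqref{eq:onein}. Put
\[
m_1=m_0\lfloor L^{33/4}\rfloor\sim n^{2/3}L^{1/4}.
\]

\subsection{Distant pairs}

\begin{proposition}
\label{prop:pairin}
If $j,j'\in J$ and $|j-j'|>m_1$, then $\Prob(X_j\le-h,\ X_{j'}\le-h)\le n^{-1/2}$.
\end{proposition}

\begin{proof}
Let $x=(4L)^{1/3}$ and $v=v_j$. On the good event, $X_j\le-h$ implies $Y(v)\le-0.99\,x\varsigma(v)$, by Proposition~\ref{prop:indep}(a). Let $u$ be the cell nearest to $av$, where $a>0$ is a small constant. By Proposition~\ref{prop:tails}(a),
\[
\Prob\bigl(Y(u)\le-0.04\,x\varsigma(v)\bigr)\le Ce^{-cL/a}\le1/n .
\]
Outside these exceptional events, $X_j\le-h$ implies
\[
T(u,v)\le y:=\mu(v-u)-0.94\,x\varsigma(v).
\]
By \eqref{eq:bdmmz}, this last event has probability at most $n^{-0.27}$.

Consider the strip of half-width $a'm_1$ about the segment from $av$ to $v$. If the constant $a'$ is small, the strips for $j$ and $j'$ are disjoint. Let $T^{\rm in}$ and $T^{\rm out}$ be the largest weights of paths from $u$ to $v$ that stay in the strip and that leave it, respectively. We claim that $\Prob(T^{\rm out}\le y)\ge\frac12$. Granting this, Harris's inequality gives
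\[
\tfrac12\Prob(T^{\rm in}\le y)\le\Prob(T(u,v)\le y)\le n^{-0.27}.
\]
The variables $T^{\rm in}$ for $j$ and $j'$ are independent, so the probability in the proposition is at most $4n^{-0.54}+3/n$.

To prove the claim, note that a path leaving the strip visits a cell $z$ within distance 1 of one of its two long sides. Let $\gamma$ minimize $\mu_\gamma(v)$. Along a given side $\mu_\gamma'(z)$ has constant sign and size comparable to $m_1$. So there is $\zeta$, with $|\zeta|$ a small multiple of $m_1/n$, such that
\[
\mu_{\gamma+\zeta}(z-u)+\mu_{\gamma-\zeta}(v-z)\le\mu(v-u)-4c_1n^{1/3}L^{1/2}
\]
along that side. Mark $O(L^6)$ cells along the side and its continuation, so that each $z$ has a marked cell $z'$ ahead of it with $r\le|z'-z|\le3r$. On the good event,
\[
T(z,z')\ge\mu(z'-z)-\eta\ge\mu_{\gamma+\zeta}(z'-z)-C\eta .
\]
Consequently
\[
T(u,z)-\mu_{\gamma+\zeta}(z-u)\le T(u,z')-\mu_{\gamma+\zeta}(z'-u)+C\eta .
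\]
By Proposition~\ref{prop:tails}(b), the right side is at most $c_1n^{1/3}L^{1/2}$ for all marked cells, except with probability $CL^6e^{-cL^{3/4}}$. The same argument with a marked cell behind $z$ bounds $T(z,v)-\mu_{\gamma-\zeta}(v-z)$. Hence $T^{\rm out}\le\mu(v-u)-2c_1n^{1/3}L^{1/2}<y$ with probability $1-o(1)$.
\end{proof}

\subsection{Peaks}

Put $Z_j=\Lambda_j-\lfloor\lambda_j\rfloor$, so that $X_j=-s_jZ_j+O(1)$. A mesh point $j$ is a {\bf peak} if, for all other mesh points $j'$ within distance $m_1$, we have $Z_j>Z_{j'}$ when $j'<j$ and $Z_j\ge Z_{j'}$ when $j'>j$. Distinct peaks are more than $m_1$ apart. Let
\[
\pi_j(k)=\Prob(Z_j\ge k\text{ and $j$ is a peak}).
\]

\begin{proposition}
\label{prop:peak}
The sequence $\pi_j(k)$ is log-concave in $k$. For $k\asymp n^{1/3}L^{1/3}$,
\[
-\log\pi_j(k)=\tfrac1{12}(ks_j/\sigma_j)^3+O(L^{3/4}).
\]
\end{proposition}

\begin{proof}
We use the discrete Pr\'ekopa--Leindler inequality \cite[Theorem 1.2]{HKS}. It states that if nonnegative functions on $\mathbb Z^D$ satisfy
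\[
f_1(x)f_2(y)\le f_3\bigl(\lfloor\tfrac{x+y}2\rfloor\bigr)\,f_4\bigl(\lceil\tfrac{x+y}2\rceil\bigr)\qquad\text{for all }x,y,
\]
then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. The conditions \eqref{eq:array}, and the conditions for $j$ to be a peak, all bound a difference of two coordinates by an integer. If two arrays satisfy them, so do both of their rounded midpoints. The rounded midpoints have the same sum as the two arrays, so the product of the probabilities is unchanged. If the arrays have $Z_j\ge k-1$ and $Z_j\ge k+1$, then both midpoints have $Z_j\ge k$. Hence $\pi_j(k-1)\pi_j(k+1)\le\pi_j(k)^2$.

In view of \eqref{eq:onein}, it remains to prove that $\pi_j(k)\ge e^{-CL^{3/4}}\Prob(Z_j\ge k)$. By Proposition~\ref{prop:tails}(a), we have $Z_{j\pm2m_1}\le n^{1/3}L^{1/2}$ with overwhelming probability, and the exceptional probability is negligible next to $\Prob(Z_j\ge k)$. Condition on values of $Z_j$ and $Z_{j\pm2m_1}$ that satisfy these bounds and $Z_j\ge k$. Condition also on all the paths below the top one. The two pieces of the top path between these three rows are then independent. Each is a free bridge conditioned to stay above the second path.

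Free bridges form a distributive lattice with log-linear weights, so the FKG inequality applies to them. Staying above the second path is an increasing event in $x_1$, and so is the event that $j$ is a peak, now that $Z_j$ is fixed. For a lower bound we may therefore ignore the second path.

Consider the rows before $j$. Put $\bar S_m=\Lambda_{j-m}-\Lambda_j-m\chi(z_c)$. This is the centered walk with tilt $z_c$, conditioned on $\bar S_{2m_1}$, and
\[
\bar S_{2m_1}\le n^{1/3}L^{1/2}+Cm_1^2/n\le D:=Cn^{1/3}L^{1/2}.
\]
Since $\lambda$ is convex, $\bar S_m\le-2$ implies $Z_{j-m}<Z_j$. The bridge is stochastically increasing in its endpoint, again by FKG, so we may assume that $\bar S_{2m_1}=D+O(1)$.

The local limit theorem for large deviations \cite{R} gives $\Prob(\bar S_m=y)\asymp m^{-1/2}e^{-y^2/2Vm}$ for the unconditioned walk, at lattice values $|y|\le m^{3/5}$. Thus the bridge has $-2\sqrt{m_1}\le\bar S_{m_1}\le-\sqrt{m_1}$ with probability at least $ce^{-CD^2/m_1}\ge e^{-CL^{3/4}}$.

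Given $\bar S_{m_1}$, the increments over the first $m_1/m_0$ mesh intervals are exchangeable. At least one cyclic shift of them keeps all partial sums on or below the chord. So with conditional probability at least $m_0/m_1\ge L^{-9}$,
\[
\bar S_{lm_0}\le\frac{lm_0}{m_1}\bar S_{m_1}\le-\frac{m_0}{\sqrt{m_1}}\le-2\qquad(1\le l\le m_1/m_0).
\]
The rows after $j$ are handled in the same way, using $\Lambda_{j+m}-\Lambda_j+m\chi(z_c)$, which is the negative of a centered bridge.
\end{proof}

\subsection{Counting the excursions}

\begin{proof}[Proof of Proposition~\ref{prop:count} for $\nu_-$]
Let $\Pi(h)$ be the expected number of peaks $j$ that lie in blocks and have $X_j\le-h$. This is a nonincreasing function of $h$. We first show that for admissible $h$,
\begin{equation}
\label{eq:sandwich}
\nu_-(h+C\eta)-o(1)\le\Pi(h)\le\nu_-(h)+o(1).
\end{equation}
The right inequality follows from the Bonferroni inequality and Proposition~\ref{prop:pairin}, since only $n^{1/3+o(1)}$ pairs of mesh points share a block.

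For the left inequality, suppose that the good event holds and that a block has $\min X_j\le-h-C\eta$. Take the first mesh point that maximizes $Z$ in the block. It has $X_j\le-h$, by Proposition~\ref{prop:indep}(a) and because $s_j$ varies by only $O(n^{-1/3}Q)$ in a block. It is a peak unless it lies within $m_1$ of an end of the block. There are at most $n^{1/3}L^C/Q$ mesh points of that kind in all, and they contribute $o(1)$.

Next we compare levels. The sequence $a(k)=-\log\pi_j(k)$ is convex. For $k\asymp n^{1/3}L^{1/3}$ and $l=\lfloor kL^{-1/8}\rfloor$,
\[
\frac{a(k)-a(k-l)}l\le a(k+1)-a(k)\le\frac{a(k+l)-a(k)}l .
\]
By Proposition~\ref{prop:peak}, both outer terms equal $(1+O(L^{-1/8}))\,k^2s_j^3/4\sigma_j^3$. Suppose that $h,h'$ are admissible and $\Phi_-(h')-\Phi_-(h)\to y$. Summing these increments shows that the $j$th term of $\Pi(h')$ is
\[
\exp\bigl(-(\sigma/\sigma_j)^3y+o(1)\bigr)
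\]
times the $j$th term of $\Pi(h)$. By \eqref{eq:onein}, the terms with $|\theta_j|>L^{-1/16}$ total $o(1)$ at both levels. For the others $\sigma_j/\sigma\to1$. Hence
\begin{equation}
\label{eq:ratio}
\Pi(h')=(e^{-y}+o(1))\,\Pi(h)+o(1).
\end{equation}

It remains to locate the critical level. Let $C_2$ be a large constant. If $\Phi_-(h)=L/3+C_2\log L$, then $\Pi(h)\to0$ by \eqref{eq:onein}. Suppose instead that $\Phi_-(h)=L/3-C_2\log L$. Choose $n^{1/3}L^{-10}$ rows in blocks, with $|\theta_j|\le1/L$ and at mutual distances at least $n^{2/3}L^8$. Their variables $\tilde X_j$ are independent. By \eqref{eq:onein}, each is below $-h-2C\eta$ with probability at least $n^{-1/3}L^{11}$. So with probability tending to 1 some block has $\min X_j\le-h-C\eta$, and \eqref{eq:sandwich} gives $\Pi(h)\ge1-o(1)$.

Between these two levels let $h^*$ be the supremum of the $h$ with $\Pi(h)\ge\frac12$. Then $\Pi(h^*-1)\ge\frac12>\Pi(h^*+1)$, and \eqref{eq:ratio} with $y=0$ gives $\Pi(h^*)\to\frac12$. Set $\tau_n^-=\Phi_-(h^*)-\log2$. The assertion now follows from \eqref{eq:sandwich} and \eqref{eq:ratio}.
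\end{proof}

\section{Conclusion of Proof}
\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Fix $y^+$ and $y^-$, and define $h^\pm$ by $\Phi_\pm(h^\pm)=\tau_n^\pm+y^\pm$. By Proposition~\ref{prop:ends} we may replace $M^+$ by $\max_JX_j$ and $M^-$ by $-\min_JX_j$. The gaps can be discarded. Indeed, they contain at most $n^{1/3}L^C/Q$ mesh points, and each of these passes the level $h^+-C\eta$ or $-h^-+C\eta$ with probability at most $n^{-1/3}L^C$.

For each block consider the events
\[
E_\cB^+=\Bigl\{\max_{j\in\cB}\tilde X_j\ge h^+\Bigr\},\qquad
E_\cB^-=\Bigl\{\min_{j\in\cB}\tilde X_j\le-h^-\Bigr\}.
\]
By Propositions~\ref{prop:indep} and~\ref{prop:count}, $\sum_\cB\Prob(E^\pm_\cB)\to e^{-y^\pm}$. Each term is at most $n^{-1/3}QL^C$. The event $E_\cB^+$ is increasing and $E_\cB^-$ is decreasing, so Harris's inequality gives $\Prob(E^+_\cB\cap E^-_\cB)\le\Prob(E^+_\cB)\Prob(E^-_\cB)$. Distinct blocks are independent. The probability that none of these events occurs is therefore
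\[
\prod_\cB\bigl(1-\Prob(E_\cB^+\cup E_\cB^-)\bigr)\longrightarrow\exp\bigl(-e^{-y^+}-e^{-y^-}\bigr).
\]
The limit is unchanged when the levels move by $O(\eta)$, so it also holds for the $X_j$. The variables $\tilde X_j$ of the four regions are independent, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $p=\frac12$, so that $\|\cdot\|$ is $\sqrt2$ times the Euclidean norm and $\sigma/\sqrt2=2^{-5/6}n^{1/3}$. Every domino with an edge on the boundary of the diamond is polar. Hence the boundary of the temperate zone lies in the union of $\partial N$ and its three analogues.

Conversely, with probability tending to 1, the extremes of $\|\cdot\|$ on $\partial N$ are attained up to $O(1)$ at ends of rows in $J$. These points have $|x|\le(p-c)n$ and $y\ge cn$. By \eqref{eq:apart} they are far from the other polar regions, so they border the temperate zone. By \eqref{eq:apart} again, the origin is temperate. Thus $\pm(\sqrt2R_n^\pm-n)$ equals, up to $O(1)$, the largest of the four values of $M^\pm$.

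The maximum of four independent Gumbel variables is a Gumbel variable plus $\log4$. If $\Phi_\pm(h)=L/3+\Delta$ with $\Delta=O(\log L)$, then
\[
h=\sigma(L/4)^{2/3}\Bigl(1+\frac{2\Delta+o(1)}L\Bigr)\qquad\text{or}\qquad
h=\sigma(4L)^{1/3}\Bigl(1+\frac{\Delta+o(1)}L\Bigr),
\]
respectively. Substituting $\Delta=\tau_n^\pm-L/3+\log4+\xi^\pm$ gives the stated formulas, with $\beta_n=\tau_n^--L/3+\log4$.

Finally, the boundary of the temperate zone lies in the annulus with radii $R_n^\pm$, touches both of its circles, and meets every ray from the origin. Its Hausdorff distance from the arctic circle is therefore the larger of $R_n^+-n/\sqrt2$ and $n/\sqrt2-R_n^-$. With probability tending to 1, this is the first.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

The temperate zone reaches farther beyond the arctic circle than the polar regions reach inside it, by a factor of about $\frac14(\log n)^{1/3}$. The reason is visible in the proofs: an outward excursion needs to move only one path, while an inward excursion must push many. Both extremes arise near the middle of an arc, where the scale $\sigma_j$ is largest.

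What remains open is the exact form of $\beta_n$. We offer only a heuristic guess. In the units of the Airy process, an inward excursion to depth $x$ should last for a time of order $x^{-4}$, and the Tracy--Widom lower tail has order $x^{-1/8}e^{-x^3/12}$. Taking $x\asymp L^{1/3}$, and allowing for an effective angular window of width $L^{-1/2}$, suggests that $\beta_n-\frac{19}{24}\log\log n$ converges. A proof would seem to require a local limit for the paths near the bottom of an inward excursion, which the log-concavity argument avoids.

\begin{thebibliography}{99}

\bibitem{AH}
A.~Aggarwal and J.~Huang, Edge statistics for lozenge tilings of polygons, II: Airy line ensemble. arXiv:2108.12874

\bibitem{BDMMZ}
J.~Baik, P.~Deift, K.~McLaughlin, P.~Miller, and X.~Zhou, Optimal tail estimates for directed last passage site percolation with geometric random variables. \emph{Adv. Theor. Math. Phys.} \textbf{5} (2001), 1207--1250

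\bibitem{BKM}
J.~Baslingker, M.~Krishnapur, and M.~Madiman, Log-concavity in one-dimensional Coulomb gases and related ensembles. arXiv:2412.15116

\bibitem{BB}
R.~Basu and S.~Bhattacharjee, Limit theorems for extrema of Airy processes. arXiv:2406.11826

\bibitem{CP}
L.~Chen and F.~Pu, Gumbel fluctuations of the maximum of the Airy$_1$ process. arXiv:2611.23658

\bibitem{CEP}
H.~Cohn, N.~Elkies, and J.~Propp, Local statistics for random domino tilings of the Aztec diamond. \emph{Duke Math. J.} \textbf{85} (1996), 117--166

\bibitem{CH}
I.~Corwin and A.~Hammond, Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} \textbf{195} (2014), 441--508

\bibitem{CQR}
I.~Corwin, J.~Quastel, and D.~Remenik, Continuum statistics of the Airy$_2$ process. \emph{Comm. Math. Phys.} \textbf{317} (2013), 347--362

\bibitem{EKLP}
N.~Elkies, G.~Kuperberg, M.~Larsen, and J.~Propp, Alternating sign matrices and domino tilings. \emph{J. Algebr. Comb.} \textbf{1} (1992), 111--132, 219--234

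\bibitem{EJS}
E.~Emrah, C.~Janjigian, and T.~Sepp\"al\"ainen, Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285

\bibitem{HKS}
D.~Halikias, B.~Klartag, and B.~A.~Slomka, Discrete variants of Brunn--Minkowski type inequalities. \emph{Ann. Fac. Sci. Toulouse Math.} \textbf{30} (2021); arXiv:1911.04392

\bibitem{H}
J.~Huang, Edge statistics for lozenge tilings of polygons, I: Concentration of height function on strip domains. arXiv:2108.12872

\bibitem{JPS}
W.~Jockusch, J.~Propp, and P.~Shor, Random domino tilings and the arctic circle theorem. arXiv:math/9801068

\bibitem{J00}
K.~Johansson, Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} \textbf{209} (2000), 437--476

\bibitem{J05}
K.~Johansson, The arctic circle boundary and the Airy process. \emph{Ann. Probab.} \textbf{33} (2005), 1--30

\bibitem{JN}
K.~Johansson and E.~Nordenstam, Eigenvalues of GUE minors. \emph{Electron. J. Probab.} \textbf{11} (2006), 1342--1371

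\bibitem{LZ}
Y.~Liao and J.~Zhang, Arctic edge fluctuations of the domain-wall six-vertex model. arXiv:2612.09921

\bibitem{P}
J.~Pickands III, Upcrossing probabilities for stationary Gaussian processes. \emph{Trans. Amer. Math. Soc.} \textbf{145} (1969), 51--73

\bibitem{R}
W.~Richter, Local limit theorems for large deviations. \emph{Theory Probab. Appl.} \textbf{2} (1957), 206--220

\end{thebibliography}
\end{document}
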